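\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newenvironment{proof}{\noindent{\it Proof.}\enskip}{\hfill$\square$\vspace*{2ex}}
\newcommand{\ex}{{\mathrm{ex}}}
\newcommand{\cl}{{\mathrm{cl}}}
\newcommand{\rk}{{\mathrm{rk}}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\cJ{{\cal J}}
\def\cT{{\cal T}}
\def\bT{{\mathbb T}}

\title{\huge\bf Tur\'an exponents of hypergraph forests and restricted intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $m(n,k,L)$ be the largest number of $k$-subsets of an $n$-set with all pairwise
intersection sizes in $L$. This function of Deza, Erd\H os and Frankl is the Tur\'an number
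of a family of hypergraph forests with two edges.
The delta-system method shows that every finite family of forests has Tur\'an number
$n^{\alpha+o(1)}$, where $\alpha$ is the optimum of an entropy problem.
Our main theorem encodes an arbitrary matroid in a pair $(k,L)$.
Together with a theorem of Yashfe it implies that no algorithm can decide whether
$m(n,k,L)=n^{r+o(1)}$ for given $k$, $L$ and an integer $r$.
We also disprove F\"uredi's conjecture that the exponent exceeds the rank of $(k,L)$ minus one.
It fails at rank three, the first possible value, and the gap between the rank and the exponent
can be arbitrarily large.
\end{abstract}

\section{Definitions: forests, closure systems, polymatroids}

We write $[n]=\{1,\dots,n\}$. A {\it $k$-graph} is a family of $k$-element sets.
For a collection $\bT$ of $k$-graphs, the {\it Tur\'an number} $\ex(n,\bT)$ is the largest size
of a $k$-graph on $[n]$ containing a copy of no member of $\bT$.
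A {\it $\Delta$-system} with {\it kernel} $A$ is a family in which any two members meet exactly in $A$.

A {\it generalized $k$-forest}, or just {\it forest}, is a $k$-graph with an ordering
$E_1,\dots,E_q$ of its edges in which each {\it defining set}
$$A_i:=E_i\cap(E_1\cup\dots\cup E_{i-1}),\qquad 2\le i\le q,$$
lies in some earlier edge $E_{a(i)}$. Note that $A_i=E_i\cap E_{a(i)}$.
Our forests have at least two edges, and each comes with a fixed ordering.

A {\it closure system} on $[k]$ is a family $\cC$ of subsets, called {\it flats}, that contains $[k]$
and is closed under intersection. The smallest flat containing $S$ is denoted by $\cl(S)$, and
we say that $S$ {\it spans} it. The flats other than $[k]$ are {\it proper}.
The {\it rank} of $\cC$ is the least size of a set spanning $[k]$.

A {\it polymatroid} on $[k]$ is a monotone submodular real set function $h$ with $h(\emptyset)=0$.
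It is {\it normalized} if $h(\{v\})\le1$ for all $v$.
The integer-valued normalized polymatroids are the rank functions of matroids.
Put $h(S|T):=h(S\cup T)-h(T)$. This is a polymatroid as a function of $S$,
and it is non-increasing in $T$.
A set $A$ is a {\it flat} of $h$ if $h(\{v\}|A)>0$ for every $v\notin A$.
These flats form a closure system, and $h(\cl(S))=h(S)$.

We need Shearer's inequality~\cite{CGFS} in the following form.
If each point of $U$ lies in at least $s$ of the sets $U_1,\dots,U_N\subseteq U$, then
\begin{equation}\label{eq:shearer}
 s\cdot h(U)\le h(U_1)+\dots+h(U_N).
\end{equation}
To see this, order $U$ and let $\delta_v$ be the increment of $h$ when $v$ is added to its
predecessors. Then $h(U)=\sum_{v\in U}\delta_v$ and $h(U_i)\ge\sum_{v\in U_i}\delta_v$.

Random variables $X_1,\dots,X_k$ with finite ranges define the polymatroid $S\mapsto H(X_S)$,
where $X_S=(X_i)_{i\in S}$ and $H$ is the binary Shannon entropy.
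A polymatroid is {\it almost entropic} if it is a limit of positive multiples of such entropy functions.
By~\cite{ZY97} this is the same as being a limit of entropy functions.
A matroid is almost entropic if its rank function is.

\section{Preliminaries: trees, sunflowers, restricted intersections}

F\"uredi~\cite{Ftrees} proved $\ex(n,\cT)\le(v-k){n\choose k-1}$ for every forest $\cT$ on $v$ vertices.
If no vertex belongs to all edges of $\cT$, the order of magnitude is therefore $n^{k-1}$.
Much is known about the constant. It was found for expansions of graph forests in~\cite{Ftrees}
($k\ge4$) and by Kostochka, Mubayi and Verstra\"ete~\cite{KMV} ($k=3$),
and for a larger class by F\"uredi and Jiang~\cite{FJ}.
Kalai's conjecture on tight trees has recently been proved, see~\cite{MV}.

When the edges have a common vertex, even the exponent is a question.
For two edges meeting in $\ell$ points it is $\max\{\ell,k-\ell-1\}$,
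by Frankl and F\"uredi~\cite{FF85}. The same holds for $\Delta$-systems with a kernel
of size $\ell$, see~\cite{FF87,BBS}.

Forbidding several two-edge forests gives the problem with which Deza, Erd\H os and Frankl~\cite{DEF}
began the delta-system method. For a nonempty set $L\subseteq\{0,\dots,k-1\}$ let
$$m(n,k,L):=\max\Big\{|\cF|:\ \cF\subseteq{[n]\choose k},\ |F\cap F'|\in L
  \mbox{ for all distinct }F,F'\in\cF\Big\}.$$
They showed that $m(n,k,L)=O(n^{|L|})$. Frankl and Wilson~\cite{FW} proved modular versions
of this bound. Frankl~\cite{Frat} showed that for every rational $\alpha\ge1$ some pair $(k,L)$ has
$m(n,k,L)=\Theta(n^\alpha)$. The cases $k\le12$ were studied by Frankl, Ota and
Tokushige~\cite{FOT}. For surveys see~\cite{FT,Kup}.

Call a closure system or a polymatroid on $[k]$ {\it $L$-admissible} if the size of each proper flat
belongs to $L$. The {\it rank} $r(k,L)$ is the largest rank of an $L$-admissible closure system.
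It can be found by a finite search. F\"uredi's structure theorem~\cite{F83},
Lemma~\ref{le:delta} below, gives
\begin{equation}\label{eq:rank}
 m(n,k,L)=O(n^{r(k,L)}).
\end{equation}
He conjectured that this determines the exponent up to rounding.

\begin{conjecture}[F\"uredi, see \cite{FOT,FT,RT}]\label{conj}
For all $k$ and $L$ there is an $\varepsilon>0$ such that $m(n,k,L)=\Omega(n^{r(k,L)-1+\varepsilon})$.
\end{conjecture}

This is true when $r(k,L)\le2$, see~\cite{F83}. In particular, one can decide whether
$m(n,k,L)$ is linear in $n$. For further cases see~\cite{FOT} and R\"odl and Tengan~\cite{RT}.

Our aim is to show that the conjecture is false, and that no computable parameter can
take the place of the rank and give the exact exponent.

\section{Generalized $k$-forests, the exponent exists}

A polymatroid $h$ on $[k]$ {\it supports} a forest $\cT$ if the vertices of $\cT$ can be colored with $[k]$
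so that each edge has all $k$ colors, and the set of colors of each defining set is a flat of $h$.
For a finite nonempty collection $\bT$ of $k$-forests put
$$\alpha(\bT):=\sup h([k]),$$
where $h$ runs over the normalized almost entropic polymatroids on $[k]$ that support no member of $\bT$.
The zero polymatroid is one of these. Being a flat is an open condition on $h$,
so the polymatroids in question form a compact set and the supremum is attained.

\begin{theorem}\label{th:exp}
For every finite nonempty collection $\bT$ of generalized $k$-forests,
$$n^{\alpha(\bT)-o(1)}\le\ex(n,\bT)\le O(n^{\alpha(\bT)}).$$
\end{theorem}

The proof joins two known tools. One is the passage from entropies to sets of typical sequences,
as used by Chan and Yeung~\cite{CY}, and by Gogacz and Toru\'nczyk~\cite{GT} for tables with
functional dependencies. The other is the following lemma. In a $k$-partite $k$-graph,
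the {\it pattern} of a set of vertices is the set of indices of the parts that it meets.

\begin{lemma}[F\"uredi~\cite{F83}]\label{le:delta}
For all $k$ and $s$ there is a $c>0$ such that every $k$-graph $\cF$ has a $k$-partite subfamily
$\cF^*$ with $|\cF^*|\ge c|\cF|$ and the following properties.
There is an intersection-closed family $\cJ$ of proper subsets of $[k]$ such that, for each $F\in\cF^*$,
the patterns of the sets $F\cap F'$, $F'\in\cF^*\setminus\{F\}$, are exactly the members of $\cJ$.
Each such $F\cap F'$ is the kernel of a $\Delta$-system of $s$ members of $\cF^*$.
\end{lemma}

\noindent{\it Proof of Theorem~\ref{th:exp}.}\enskip
Let $\cF\subseteq{[n]\choose k}$ be nonempty and $\bT$-free. Apply Lemma~\ref{le:delta} with $s$ larger than the
number of vertices of any member of $\bT$. Let $(X_1,\dots,X_k)$ be a uniformly random member of
$\cF^*$, listed by parts, and let $h(S):=H(X_S)/\log_2n$. This polymatroid is normalized and
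almost entropic.

Every proper flat $A$ of $h$ belongs to $\cJ$. Indeed, for each $v\notin A$ there are two members
of $\cF^*$ that agree on the parts in $A$ and differ on part $v$.
So some member of $\cJ$ contains $A$ and avoids $v$, and $A$ is the intersection of these members.

Suppose that $h$ supports $\cT\in\bT$. Map $E_1$ onto any member of $\cF^*$, sending color $j$ to part $j$,
and continue edge by edge. The image of $A_i$ lies in the image of $E_{a(i)}$ and has a pattern in $\cJ$.
It is therefore the kernel of a $\Delta$-system of size $s$. One member of this $\Delta$-system
contains no used vertex outside the kernel, and we map $E_i$ onto it.
This embeds $\cT$, a contradiction. Hence $h([k])\le\alpha(\bT)$,
that is, $c|\cF|\le|\cF^*|\le n^{\alpha(\bT)}$.

For the lower bound take an optimal $h$ and $\varepsilon>0$. Choose $\lambda>0$ and
$X=(X_1,\dots,X_k)$ with $|H(X_S)/\lambda-h(S)|<\varepsilon$ for all $S$.
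By continuity we may assume that all probabilities are rational.
Let $N$ be a large multiple of their common denominator, and put $Q:=2^{\lambda N}$.
Consider the $k\times N$ arrays in which each value $x$ of $X$ occurs as a column exactly
$N\Pr(X=x)$ times. Regarding the rows as vertices, with one part for each row index,
we get a $k$-partite $k$-graph $\cG$.

The number $g(S)$ of different restrictions of these arrays to the rows in $S$ is a multinomial
coefficient equal to $2^{NH(X_S)+o(N)}$. So for large $N$
$$Q^{h(S)-\varepsilon}\le g(S)\le Q^{h(S)+\varepsilon}.$$
Let $v\in\cl(S)\setminus S$. Column permutations act transitively on $\cG$, so each restriction to $S$
has $g(S\cup\{v\})/g(S)\le Q^{2\varepsilon}$ extensions to $S\cup\{v\}$.
Select one of them uniformly at random, independently for all $S$, $v$ and all restrictions to $S$.
Keep the arrays that agree with all selections.
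Each array is kept with probability at least $Q^{-2\varepsilon k2^k}$.
We obtain a family $\cG'$ of at least $Q^{h([k])-\varepsilon-2\varepsilon k2^k}$ edges on at most
$kQ^{1+\varepsilon}$ vertices.

Two members of $\cG'$ that agree on $S$ also agree on $\cl(S)$, so the pattern of their intersection
is a flat of $h$. A copy of $\cT\in\bT$ in $\cG'$, colored by the parts, would show that $h$ supports $\cT$.
Thus $\cG'$ is $\bT$-free. Consecutive allowed values of $Q$ have a constant ratio,
so the construction applies to all large $n$. Let $\varepsilon\to0$. \hfill$\square$
\vspace*{2ex}

A polymatroid supports the forest of two edges meeting in $\ell$ points if and only if it has a flat of size $\ell$.
Hence the {\it exponent} $\alpha(k,L):=\lim\log m(n,k,L)/\log n$ exists, and
\begin{equation}\label{eq:alpha}
 \alpha(k,L)=\max\{h([k]):\ h\mbox{ is normalized, almost entropic and $L$-admissible}\}.
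\end{equation}
Moreover $m(n,k,L)=O(n^{\alpha(k,L)})$.
(If $L=\{0,\dots,k-1\}$, nothing is forbidden and these statements are trivial.)

\section{The main results, encoding matroids by intersection sizes}

In \eqref{eq:alpha} only the sizes of the flats are prescribed, and a given $L$ usually admits many
unrelated closure systems. We show that the sizes alone can force any given matroid.
Recall that a matroid is {\it simple} if it has no loops and no parallel elements.

\begin{theorem}\label{th:main}
From any simple matroid $M$ of rank $r\ge1$ one can compute $k$ and $L$ with $r(k,L)=r$
such that the following holds. If $M$ is almost entropic, then $m(n,k,L)=n^{r-o(1)}$.
Otherwise $m(n,k,L)=O(n^{r-\delta})$ for some $\delta>0$.
\end{theorem}

For example, the V\'amos matroid violates the Zhang--Yeung information inequality~\cite{ZY98,DFZ}.
It yields a pair with $\alpha(k,L)<4$, although there is a normalized $L$-admissible polymatroid
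with $h([k])=4$. So submodularity does not determine the exponent. Much more is true.

\begin{corollary}\label{co:undec}
There is no algorithm that, given $k$, $L$ and an integer $r$, decides whether
$m(n,k,L)=n^{r+o(1)}$. The same holds for the question whether $\alpha(k,L)=r(k,L)$.
\end{corollary}

The source of undecidability here is Yashfe's theorem~\cite{Y} on limits of entropy functions,
quoted in Section~\ref{S:main}. Our contribution is the reduction.
Thus exponents of hypergraph forests cannot be determined by an algorithm,
even for collections of forests with two edges each.

The second main result disproves Conjecture~\ref{conj}. It does not depend on~\cite{Y}.

\begin{theorem}\label{th:counter}
{\rm(a)} For $k=194$ and $L=\{0,5,10,15,20,56,61,107\}$ we have
$$r(k,L)=3\quad\mbox{and}\quad m(n,k,L)=\Theta(n^2).$$
{\rm(b)} For all integers $d\ge1$ and $N\ge3$ there are $k$ and $L$ with
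$$r(k,L)=2d\quad\mbox{and}\quad m(n,k,L)=\Theta\big(n^{dN/(N-1)}\big).$$
\end{theorem}

By (a) the conjecture fails at the first rank where it was open.
By (b) the weaker bound $\Omega(n^{r(k,L)-1})$ fails as well: take $d=2$ and $N=4$,
with rank $4$ and exponent $8/3$. In fact the exponent can be less than $(\frac12+\varepsilon)r(k,L)$
for arbitrarily large rank. The case $d=1$ of (b) is of the kind found by Frankl~\cite{Frat},
and the idea of giving independent weights to different types of points comes from that paper.

\section{The product construction}\label{S:product}

Let $W_1,\dots,W_k$ be sets, not necessarily distinct, of size at most $t$ and with union $W$.
To each $y\in[Q]^W$ assign the $k$-set $\{(i,y|_{W_i}):i\in[k]\}$.
This gives $Q^{|W|}$ sets on at most $kQ^t$ vertices.
If $y$ and $y'$ agree exactly on $U\subsetneq W$, their $k$-sets meet in $|I(U)|$ points,
where $I(U):=\{i:W_i\subseteq U\}$. So if $L$ contains all these numbers, then
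\begin{equation}\label{eq:lower}
 m(n,k,L)=\Omega(n^{|W|/t}).
\end{equation}
The sets $I(U)$, $U\subseteq W$, form an $L$-admissible closure system.
Its rank is the least number of the sets $W_i$ that cover $W$.

For Theorem~\ref{th:counter}(a) let $W$ be the edge set of $K_4$.
List every single edge $5$ times and every triangle $41$ times. Then $k=30+164=194$.
The triangle-free subgraphs give $|I(U)|\in\{0,5,10,15,20\}$.
A triangle, a triangle with a pendant edge, and $K_4$ minus an edge give $56$, $61$ and $107$.
Two triangles do not cover $K_4$. Hence $r(k,L)\ge3$ and $m(n,k,L)=\Omega(n^2)$.

For Theorem~\ref{th:counter}(b) let $W$ be the union of $d$ disjoint $N$-sets, called {\it levels}.
On level $t$ list every singleton $a_t$ times and every $(N-1)$-subset $b_t$ times. Put
$$k_t:=N(a_t+b_t),\qquad \eta_t:=k_{t+1}+\dots+k_d,\qquad k:=\eta_0,$$
where $\eta_d=0$. Fix distinct primes $p_1,\dots,p_d>N$.
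Choose the multiplicities, in the order $t=d,d-1,\dots,1$, so that
\begin{equation}\label{eq:ab}
 b_t>\eta_t,\qquad a_t>N^3b_t,\qquad b_t\equiv1\pmod{p_t},
\end{equation}
$b_t$ is divisible by every $p_s$ with $s\ne t$, and $a_t$ is divisible by every $p_s$.
Let $L$ consist of the numbers other than $k$ of the form
\begin{equation}\label{eq:L}
 \ell_1+\dots+\ell_d,\qquad \ell_t\in\{0,a_t,\dots,(N-2)a_t,\ (N-1)a_t+b_t,\ k_t\}.
\end{equation}
These are the numbers $|I(U)|$. Two of the listed sets are needed to cover each level.
Hence $r(k,L)\ge2d$ and $m(n,k,L)=\Omega(n^{dN/(N-1)})$.

\section{Flats modulo a prime, starting the proofs}

To control all admissible closure systems at once we use inclusion--exclusion.
Part (i) of the next lemma is a version of the Frankl--Wilson theorem~\cite{FW} for closure systems.

\begin{lemma}\label{le:mod}
Let $Y\subseteq Z$ be flats of a closure system, let $\cB$ be the family of flats $B$ with
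$Y\subseteq B\subsetneq Z$, and let $p$ be a prime.

{\rm(i)} Suppose that the sizes of the members of $\cB$ lie in at most $j$ residue classes modulo $p$,
none of which contains $|Z|$. Then $Z=\cl(Y\cup S)$ for some $S$ with $|S|\le j$.

{\rm(ii)} Suppose that $Z\ne\cl(Y\cup S)$ whenever $|S|\le1$. Let $\cE\subseteq\cB$ satisfy
$$|B|\equiv|\{E\in\cE:E\subseteq B\}|\pmod p\qquad\mbox{for all }B\in\cB.$$
Then $|Z|\equiv|\cE|\pmod p$.
\end{lemma}

\begin{proof}
For $B\in\cB$ let $c_B$ be the sum of $(-1)^{|\cB'|-1}$ over the nonempty subfamilies
$\cB'\subseteq\cB$ with intersection $B$. As $\cB$ is closed under intersection,
\begin{equation}\label{eq:ie}
 \sum_{B\in\cB,\ B\supseteq S}c_B=1\qquad\mbox{whenever $S$ lies in some member of }\cB.
\end{equation}
Suppose that $Z\ne\cl(Y\cup S)$ for all $S$ with $|S|\le j$.
Then \eqref{eq:ie} applies to every subset of $Z$ with at most $j$ points.
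Summing it over the sequences of $i$ points of $Z$ gives $|Z|^i=\sum_Bc_B|B|^i$ for $0\le i\le j$. So
\begin{equation}\label{eq:poly}
 P(|Z|)=\sum_{B\in\cB}c_BP(|B|)
\end{equation}
for every polynomial $P$ of degree at most $j$.

In (i), let $P(x)$ be the product of the factors $x-\ell$, where $\ell$ runs over representatives of the given classes.
The right side of \eqref{eq:poly} is divisible by $p$ and the left side is not, a contradiction.
In (ii), take $P(x)=x$ and then use \eqref{eq:ie}:
$$|Z|=\sum_Bc_B|B|\equiv\sum_{E\in\cE}\ \sum_{B\supseteq E}c_B=|\cE|\pmod p.$$
\end{proof}

The following observation will exclude fractional polymatroids.

\begin{lemma}\label{le:integer}
Let $h$ be a normalized polymatroid on $[k]$ such that $r:=h([k])$ is an integer and $h(A)\le r-1$
for every proper flat $A$. Then $h$ is the rank function of a matroid.
\end{lemma}

\begin{proof}
Let $A$ be a proper flat. Take a maximal proper flat $B\supseteq A$ and a point $v\notin B$.
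Since $B\cup\{v\}$ spans $[k]$,
$$1\le h(\{v\}|B)\le h(\{v\}|A)\le h(\{v\})\le1.$$
So the larger flat $\cl(A\cup\{v\})$ has value $h(A)+1$.
By downward induction $h$ is integer-valued on the flats, and hence on all sets.
\end{proof}

\section{Proof of the Main Theorem and its corollary}\label{S:main}

Let $M$ be a simple matroid on $[m]$ with rank function $\rk$ and rank $r$.
For every nonempty flat $F$ of $M$ fix a basis $B_F$ of $F$ and a prime $p_F>2^{m+1}$,
using different primes for different flats. Let $\Pi$ be the product of these primes, and put $\Lambda:=m\Pi$.
By the Chinese remainder theorem there are integers $w_1,\dots,w_m$ with
$$2^i\Lambda\le w_i<2^i\Lambda+\Pi,\qquad
 w_i\equiv\left\{\begin{array}{ll}1&\mbox{if }i\in B_F\\0&\mbox{if }i\notin B_F\end{array}\right.\pmod{p_F}.$$
Write $w(S):=\sum_{i\in S}w_i$, and define
$$k:=w([m]),\qquad L:=\{w(F):\ F\mbox{ is a proper flat of }M\}.$$
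The number $w(S)$ exceeds $\Lambda\sum_{i\in S}2^i$ by a non-negative amount smaller than $\Lambda$. Therefore
\begin{equation}\label{eq:gap}
 k<2^{m+1}\Lambda,\qquad\mbox{and}\qquad|w(S)-w(S')|>\Lambda\quad\mbox{for }S\ne S'.
\end{equation}

Replace each element $i$ of $M$ by $w_i$ parallel copies. The resulting matroid on $[k]$ is
$L$-admissible and has rank $r$, so $r(k,L)\ge r$. If $M$ is almost entropic, then so is this matroid,
since we may repeat random variables. In that case \eqref{eq:alpha} gives $\alpha(k,L)\ge r$.

Now consider any $L$-admissible closure system on $[k]$. By \eqref{eq:gap} each of its flats $A$
determines a unique flat $\varphi(A)$ of $M$ with $|A|=w(\varphi(A))$. We claim that
\begin{equation}\label{eq:span}
 A\mbox{ is spanned by at most }\rk\,\varphi(A)\mbox{ points.}
\end{equation}
Put $F:=\varphi(A)$ and $j:=\rk\,F$. If $F=\emptyset$, then $A=\emptyset$ and there is nothing to prove.
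Otherwise $|A|\equiv j\pmod{p_F}$. A flat $B\subsetneq A$ has $w(\varphi(B))<w(F)$.
So the flat $\varphi(B)$ does not contain $F$, and hence it does not contain $B_F$. It follows that
$$|B|\equiv|\varphi(B)\cap B_F|\in\{0,\dots,j-1\}\pmod{p_F}.$$
Lemma~\ref{le:mod}(i), with $Y=\cl(\emptyset)$ and $Z=A$, proves \eqref{eq:span}.
Taking $A=[k]$ we get $r(k,L)=r$, and so $\alpha(k,L)\le r$.

It remains to prove that $\alpha(k,L)=r$ forces $M$ to be almost entropic.
By \eqref{eq:alpha} there is then a normalized, almost entropic, $L$-admissible $h$ with $h([k])=r$.
By \eqref{eq:span} each proper flat of $h$ has value at most $r-1$.
So $h$ is the rank function of a matroid, by Lemma~\ref{le:integer}.
We show that its simplification is $M$.

Let $C_0$ be its set of loops and let $C_1,\dots,C_s$ be its parallel classes.
The sets $C_0$ and $C_0\cup C_j$ are flats. Put $F_0:=\varphi(C_0)$ and $F_j:=\varphi(C_0\cup C_j)$ for $j\ge1$.
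By \eqref{eq:gap} we have $|C_j|=w(F_j)-w(F_0)>\Lambda$, and so $s<2^{m+1}$.
Every flat $A$ of $h$ is the union of $C_0$ and some parallel classes. Thus
$$w(\varphi(A))=w(F_0)+\sum_{j\ge1:\ C_j\subseteq A}\big(w(F_j)-w(F_0)\big).$$
Fix $i\in[m]$. As $M$ is simple, $\{i\}$ is a flat, and $w(S)\equiv1_S(i)\pmod{p_{\{i\}}}$ for all $S$,
where $1_S$ is the indicator function of $S$. Reducing the last identity modulo $p_{\{i\}}$ gives
\begin{equation}\label{eq:indicator}
 1_{\varphi(A)}(i)=1_{F_0}(i)+\sum_{j\ge1:\ C_j\subseteq A}\big(1_{F_j}(i)-1_{F_0}(i)\big).
\end{equation}
This is an equality of integers, because the two sides differ by at most $s<p_{\{i\}}$.

Apply \eqref{eq:indicator} with $A=[k]$. An element of $F_0$ lies in every $F_j$, and any other element
lies in exactly one $F_j$. So the sets $F_j\setminus F_0$ partition $[m]\setminus F_0$.
They are nonempty, as $w(F_j)>w(F_0)$. Now \eqref{eq:indicator} says that
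$$\varphi(A)=F_0\cup\bigcup_{j\ge1:\ C_j\subseteq A}F_j .$$
In particular, $\varphi$ preserves strict inclusion.
Every flat of $h$ belongs to a chain of $r+1$ flats, and $\varphi$ maps this chain to a chain of $r+1$ flats of $M$.
Consequently $\rk\,\varphi(A)=h(A)$ for every flat $A$.
It follows that $F_0=\emptyset$ and that each other $F_j$ is a single element.
After renumbering, $s=m$ and $F_j=\{j\}$.

Choose $v_j\in C_j$, and write $v_S:=\{v_j:j\in S\}$.
Since $S\subseteq\varphi(\cl(v_S))$, we have $\rk\,S\le h(v_S)$.
Conversely, suppose that $v_S$ is independent for $h$. For each $j\in S$ the flat
$\varphi(\cl(v_{S\setminus\{j\}}))$ of $M$ contains $S\setminus\{j\}$ and avoids $j$.
So $S$ is independent in $M$. Hence $\rk\,S=h(v_S)$ for all $S$.
Thus $M$ is a restriction of $h$, and it is almost entropic.
This proves Theorem~\ref{th:main}. \hfill$\square$
\vspace*{2ex}

For the corollary we quote two results. The {\it free expansion} of an integer-valued polymatroid $g$ on $[m]$
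is the matroid on a union of disjoint sets $D_i$, $|D_i|=g(\{i\})$, with rank function
$$S\mapsto\min_{T\subseteq[m]}\Big(g(T)+\Big|S\setminus\bigcup_{i\in T}D_i\Big|\Big).$$
In this matroid $\bigcup_{i\in T}D_i$ has rank $g(T)$.

\begin{lemma}[Mat\'u\v s~\cite{Mat}]\label{le:matus}
An integer-valued polymatroid is almost entropic if and only if its free expansion is.
\end{lemma}

\begin{lemma}[Yashfe~\cite{Y}]\label{le:yashfe}
There is no algorithm that, given $m$ and an integer-valued function on the subsets of $[m]$,
decides whether this function is a limit of entropy functions.
\end{lemma}

\noindent{\it Proof of Corollary~\ref{co:undec}.}\enskip
Let $g$ be an integer-valued set function. If $g$ is not a polymatroid, it is not almost entropic,
and if $g=0$, it is. Otherwise form its free expansion, delete the loops, and keep one element of each parallel class.
The last two steps do not affect being almost entropic. We get a simple matroid of some rank $r\ge1$,
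and Theorem~\ref{th:main} turns it into a pair $(k,L)$ with $r(k,L)=r$.
By Lemma~\ref{le:matus}, $\alpha(k,L)=r$ if and only if $g$ is almost entropic.
Now apply Lemma~\ref{le:yashfe}. \hfill$\square$

\section{Proof of the counterexamples}

The lower bounds in Theorem~\ref{th:counter} were proved in Section~\ref{S:product}.
By \eqref{eq:alpha} and the sentence after it, we have to bound the rank of every $L$-admissible closure system,
and the value $h([k])$ of every normalized $L$-admissible polymatroid.

\medskip
\noindent{\it Proof of {\rm(a)}.}\enskip
The members of $L$ are congruent to $0$, $1$ or $2$ modulo $5$, and $194\equiv4$.
So $r(k,L)\le3$ by Lemma~\ref{le:mod}(i).

Suppose that $h$ is normalized and $L$-admissible, with $h([k])>2$. Then no two points span $[k]$.
Call a proper flat {\it small} if its size is at most $20$, {\it medium} if its size is $56$ or $61$,
and {\it large} if its size is $107$. Let $\cE$ be the family of inclusion-minimal medium flats.
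We apply Lemma~\ref{le:mod} with $p=5$ and $Y=\cl(\emptyset)$.

By part (i) of that lemma each $E\in\cE$ is spanned by at most one point, so $h(E)\le1$.
Two members of $\cE$ meet in a small flat. Hence two of them cover at least $92$ points,
and three cover at least $168-60=108$ points.
So a medium flat contains exactly one member of $\cE$, and a large flat contains at most two.
A large flat is a maximal proper flat. It cannot be spanned by at most one point,
for then two points would span $[k]$.
By part (ii), applied to the members of $\cE$ inside it, it contains exactly two members of $\cE$.
A second application of (ii), with $Z=[k]$, gives $|\cE|\equiv4\pmod5$.

Take distinct $E_1,\dots,E_4\in\cE$. The flat $H_{ij}:=\cl(E_i\cup E_j)$ is spanned by two points,
so it is proper. It is therefore large, and $E_i,E_j$ are the only members of $\cE$ in it.
Thus $H_{12}\cap H_{13}$ is medium and $H_{12}\cap H_{34}$ is small. As $2\cdot107-20=194$,
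\begin{equation}\label{eq:cover}
 H_{12}\cup H_{34}=[k],
\end{equation}
and likewise for the other two perfect matchings of $\{1,2,3,4\}$.
A fifth member of $\cE$ would meet both $H_{12}$ and $H_{34}$ in small flats, and so have at most $40$ points.
Hence $\cE=\{E_1,\dots,E_4\}$, and the $H_{ij}$ are the only large flats.

For $v\in[k]$ let $G(v)$ be the graph on $\{1,2,3,4\}$ whose edges are the pairs $ij$ with $v\in H_{ij}$.
By \eqref{eq:cover} it has an edge in each perfect matching. Let $e(v)$ be its number of edges,
$q(v)$ its number of pairs of adjacent edges, and $s(v)$ its number of vertices of degree three.
The possibilities are listed below, where $K_3^+$ is a triangle with a pendant edge
and $K_4^-$ is $K_4$ minus an edge.
$$\begin{array}{c|ccccc}
 G(v)&K_3&K_{1,3}&K_3^+&K_4^-&K_4\\ \hline
 e(v)&3&3&4&5&6\\
 q(v)&3&3&5&8&12\\
 s(v)&0&1&1&2&4
\end{array}$$
We see that $q(v)\ge2e(v)-4+s(v)$, with equality unless $G(v)$ is a triangle.
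Also, $i$ has degree three in $G(v)$ whenever $v\in E_i$. Summing over $v$,
$$732=12\cdot61\ge\sum_vq(v)\ge2\cdot6\cdot107-4\cdot194+4\cdot56=732.$$
So equality holds throughout. No $G(v)$ is a triangle, and every $H_{ij}\cap H_{il}$ with $j\ne l$ has $61$ points.
Each $E_i$ has $56$ points, namely those $v$ for which $i$ has degree three in $G(v)$.

If a graph $G$ on $\{1,2,3,4\}$ contains a triangle, then the flat $\bigcap_{ij\in G}H_{ij}$ contains
no member of $\cE$. It is small, so its size is divisible by $5$. By inclusion--exclusion,
the number of points with $G(v)=G$ is also divisible by $5$.

Let $c$ be the number of points with $G(v)=K_4$, and $f_{ij}$ the number with $G(v)=K_4-ij$.
For $i=1,2,3$ let $x_i$ count the points for which $G(v)$ is the triangle $123$ plus the edge $i4$.
For the five points of $(H_{12}\cap H_{13})\setminus E_1$, the graph $G(v)$ contains $12$ and $13$ but not $14$.
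It therefore contains $23$, and at least one of $24$ and $34$. This gives the first of the equations
$$x_2+x_3+f_{14}=5,\qquad x_1+x_3+f_{24}=5,\qquad x_1+x_2+f_{34}=5,$$
and the others follow by symmetry. So each $f_{i4}$ is $0$ or $5$, and $f_{14}+f_{24}+f_{34}$ is odd.
The same argument applies with any vertex in place of $4$.
Thus all degrees of the graph $\Phi:=\{ij:f_{ij}=5\}$ are odd. Furthermore
$$4\cdot56=\sum_vs(v)=194+5|\Phi|+3c,$$
so $|\Phi|$ is divisible by $3$. Hence $\Phi$ is not a perfect matching, and it has a vertex of degree three.
We may assume that this vertex is $4$.

Let $V$ be the set of points lying in at least two of $E_1,E_2,E_3$.
For $j=1,2,3$, the five points with $G(v)=K_4-j4$ belong to $V$ and lie outside $H_{j4}$, and so outside $E_4$.
Hence $V\cup E_4$ has at least $71$ points and is contained in no large flat. It spans $[k]$, and so
$$1\ge h(E_4)\ge h([k]\,|\,V).$$
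The set $E_1\cup E_2\cup E_3$ also spans $[k]$. Using \eqref{eq:shearer},
$$3\ge\sum_{i=1}^3h(E_i)\ge\sum_{i=1}^3\big(h(E_i\cap V)+h(E_i|V)\big)\ge2h(V)+h([k]\,|\,V).$$
Adding the last two inequalities gives $4\ge2h([k])$, a contradiction. \hfill$\square$

\medskip
\noindent{\it Proof of {\rm(b)}.}\enskip
Consider an $L$-admissible closure system, with $L$ as in \eqref{eq:L}.
A flat $A$ misses $\sum_t(k_t-\ell_t)$ points of $[k]$.
The $t$-th term of this sum is $0$, or $a_t+(N-1)b_t$, or at least $2a_t+Nb_t$.
Call $A$ {\it $t$-full} if the first $t$ terms vanish.
For $t\ge1$, a $t$-full flat misses at most $\eta_t$ points, while by \eqref{eq:ab} any other flat
misses at least $a_t>2\eta_t$ points. So the $t$-full flats are closed under intersection.
Let $Z_t$ be the smallest one. Then
$$\cl(\emptyset)=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_d=[k].$$
It suffices to prove two statements for each $t\ge1$.
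First, $Z_t$ is spanned by $Z_{t-1}$ and at most two points.
Second, if the closure system consists of the flats of a normalized polymatroid $h$, then
\begin{equation}\label{eq:step}
 h(Z_t|Z_{t-1})\le N/(N-1).
\end{equation}

Write $Y,Z,a,b,p$ for $Z_{t-1},Z_t,a_t,b_t,p_t$. Both statements are clear if $Z$ is spanned by $Y$
and at most one point, so assume that it is not. Let $\cB$ be as in Lemma~\ref{le:mod}.
Its members are $(t-1)$-full and not $t$-full. By \eqref{eq:ab} they are of two kinds.
A {\it large} member misses at least $a$ and fewer than $a+Nb$ points of $[k]$,
and its size is $1$ modulo $p$.
A {\it small} member misses at least $2a+Nb$ points, and its size is $0$ modulo $p$.
Also $|Z|\equiv N\pmod p$.

Let $\cE$ be the family of minimal large members of $\cB$.
Distinct $E,E'\in\cE$ have a small intersection, so
\begin{equation}\label{eq:overlap}
 |[k]\setminus(E\cup E')|<2(a+Nb)-(2a+Nb)=Nb<a.
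\end{equation}
Hence no member of $\cB$ contains both $E$ and $E'$.
Thus a large member of $\cB$ contains exactly one member of $\cE$, and a small member contains none.
Lemma~\ref{le:mod}(ii) gives $|\cE|\equiv N\pmod p$. Since $p>N$, there are distinct $E_1,\dots,E_N\in\cE$.

By Lemma~\ref{le:mod}(i), applied to $Y$ and $E_i$ with $j=1$, each $E_i$ is spanned by $Y$ and
at most one point. As $E_1\cup E_2$ spans $Z$, the first statement follows.

Let $U$ be the set of points lying in at least $N-1$ of the sets $E_1,\dots,E_N$.
Then $Y\subseteq U\subseteq Z$. By \eqref{eq:overlap} and \eqref{eq:ab},
$U$ misses fewer than ${N\choose2}Nb<a$ points of $[k]$.
So no member of $\cB$ contains $U$, and $U$ spans $Z$.
Applying \eqref{eq:shearer} to $h(\,\cdot\,|Y)$ we obtain
$$(N-1)\,h(Z|Y)=(N-1)\,h(U|Y)\le\sum_{i=1}^Nh(E_i\cap U\,|\,Y)\le N.$$
This is \eqref{eq:step}. Summing over $t$ gives $r(k,L)\le2d$ and $h([k])\le dN/(N-1)$. \hfill$\square$

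\section{Further problems}

It has been conjectured that $m(n,k,L)=\Theta(n^\alpha)$ for some $\alpha$, for all $k$ and $L$,
and it has been asked whether $\alpha$ can be irrational, see~\cite{Frat,FT}.
We have not settled either question. Theorem~\ref{th:exp} identifies the only possible exponent and
gives the upper bound, but its lower bound loses a factor $n^{o(1)}$.

Theorem~\ref{th:counter} leaves open how much the rank says about the exponent.

\begin{problem}
Does $\alpha(k,L)$ tend to infinity with $r(k,L)$? Is $\alpha(k,L)\ge r(k,L)/2$?
\end{problem}

Finally, Corollary~\ref{co:undec} uses many forbidden forests at the same time.
For a single forest the exponent is $k-1$ unless all edges have a common vertex,
and it is also an integer for $\Delta$-systems.

\begin{problem}
Is the exponent $\alpha(\{\cT\})$ of a single generalized forest always an integer? Can it be computed from $\cT$?
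\end{problem}

\begin{thebibliography}{99}
\small

\bibitem{BBS} D. Brada\v c, M. Buci\'c, and B. Sudakov,
Tur\'an numbers of sunflowers, {\it Proc. Amer. Math. Soc.} {\bf 151} (2023), 961--975.

\bibitem{CY} T. H. Chan and R. W. Yeung,
On a relation between information inequalities and group theory,
{\it IEEE Trans. Inform. Theory} {\bf 48} (2002), 1992--1995.

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl, and J. B. Shearer,
Some intersection theorems for ordered sets and graphs,
{\it J. Combin. Theory Ser. A} {\bf 43} (1986), 23--37.

\bibitem{DEF} M. Deza, P. Erd\H os, and P. Frankl,
Intersection properties of systems of finite sets,
{\it Proc. London Math. Soc.} {\bf 36} (1978), 369--384.

\bibitem{DFZ} R. Dougherty, C. Freiling, and K. Zeger,
Networks, matroids, and non-Shannon information inequalities,
{\it IEEE Trans. Inform. Theory} {\bf 53} (2007), 1949--1969.

\bibitem{Frat} P. Frankl,
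All rationals occur as exponents, {\it J. Combin. Theory Ser. A} {\bf 42} (1986), 200--206.

\bibitem{FF85} P. Frankl and Z. F\"uredi,
Forbidding just one intersection, {\it J. Combin. Theory Ser. A} {\bf 39} (1985), 160--176.

\bibitem{FF87} P. Frankl and Z. F\"uredi,
Exact solution of some Tur\'an-type problems, {\it J. Combin. Theory Ser. A} {\bf 45} (1987), 226--262.

\bibitem{FOT} P. Frankl, K. Ota, and N. Tokushige,
Exponents of uniform $L$-systems, {\it J. Combin. Theory Ser. A} {\bf 75} (1996), 23--43.

\bibitem{FT} P. Frankl and N. Tokushige,
Invitation to intersection problems for finite sets,
{\it J. Combin. Theory Ser. A} {\bf 144} (2016), 157--211.

\bibitem{FW} P. Frankl and R. M. Wilson,
Intersection theorems with geometric consequences, {\it Combinatorica} {\bf 1} (1981), 357--368.

\bibitem{F83} Z. F\"uredi,
On finite set-systems whose every intersection is a kernel of a star,
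{\it Discrete Math.} {\bf 47} (1983), 129--132.

\bibitem{Ftrees} Z. F\"uredi,
Linear trees in uniform hypergraphs, {\it European J. Combin.} {\bf 35} (2014), 264--272.

\bibitem{FJ} Z. F\"uredi and T. Jiang,
Tur\'an numbers of hypergraph trees, arXiv:1505.03210.

\bibitem{GT} T. Gogacz and S. Toru\'nczyk,
Entropy bounds for conjunctive queries with functional dependencies,
{\it Proc. 20th International Conference on Database Theory}, 2017.

\bibitem{KMV} A. Kostochka, D. Mubayi, and J. Verstra\"ete,
Tur\'an problems and shadows II: trees, {\it J. Combin. Theory Ser. B} {\bf 122} (2017), 457--478.

\bibitem{Kup} A. Kupavskii,
Delta-system method: a survey, arXiv:2508.20132.

\bibitem{Mat} F. Mat\'u\v s,
Two constructions on limits of entropy functions,
{\it IEEE Trans. Inform. Theory} {\bf 53} (2007), 320--330.

\bibitem{MV} D. Mubayi and J. Verstra\"ete,
Kalai's conjecture for tight trees, arXiv:2609.08012.

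\bibitem{RT} V. R\"odl and E. Tengan,
A note on a conjecture by F\"uredi, {\it J. Combin. Theory Ser. A} {\bf 113} (2006), 1214--1218.

\bibitem{Y} G. Yashfe,
On the recognition problem for limits of entropy polymatroids, arXiv:2509.06302.

\bibitem{ZY97} Z. Zhang and R. W. Yeung,
A non-Shannon-type conditional inequality of information quantities,
{\it IEEE Trans. Inform. Theory} {\bf 43} (1997), 1982--1986.

\bibitem{ZY98} Z. Zhang and R. W. Yeung,
On characterization of entropy function via information inequalities,
{\it IEEE Trans. Inform. Theory} {\bf 44} (1998), 1440--1452.

\end{thebibliography}

\end{document}
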